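# Analyticity of the top singular stratum of minimizing harmonic maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the singular set of an energy minimizing map from a domain in $\mathbb R^n$ to $S^2$ is a real-analytic $(n-3)$-manifold outside a closed set of locally finite $\mathcal H^{n-4}$ measure. In particular, the Hölder singular curves found by Hardt and Lin in dimension four are analytic away from a locally finite set. For an arbitrary analytic target, we show that a singular set without gaps is $C^\infty$ near a cylindrical tangent map, with no integrability assumption. The method extends the degenerate-equation approach of Terracini, Tortone and Vita to the higher order boundary Harnack principle.

## 1. Introduction

Let $N\subset\mathbb R^L$ be a closed real-analytic submanifold and let $\Omega\subset\mathbb R^n$ be open. A *minimizer* is a map $u\in W^{1,2}_{\rm loc}(\Omega,N)$ that locally minimizes $\int|Du|^2$. Its density is
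$$\Theta_u(z)=\lim_{\rho\to0}\rho^{2-n}\int_{B_\rho(z)}|Du|^2 .$$

### Previous results

Schoen and Uhlenbeck [SU1] proved that $\dim\operatorname{sing}u\le n-3$. Simon [Si3] proved that the singular set is rectifiable. Naber and Valtorta [NV] extended this to smooth targets and showed that its $\mathcal H^{n-3}$ measure is locally finite.

Less is known about whether the singular set is a smooth manifold.

- For $n=4$ and $N=S^2$, Hardt and Lin [HL] proved that it is locally a finite union of points and Hölder curves.
- Miśkiewicz [Mi] proved that for $N=S^2$ the top-dimensional part is a Hölder manifold in every dimension. For general targets he treated the part corresponding to indecomposable homotopy classes at their lowest energy level.
- Lin and Wang [LW] obtained Hölder curves for maps $B^5\to S^3$.
- Simon's theory of cylindrical tangent cones [Si2] gives $C^{1,\alpha}$ singular sets for minimal submanifolds, under no-gap and integrability hypotheses. The corresponding $C^{1,\alpha}$ statement for maps into $S^2$ is also attributed to him. We neither use that statement nor claim it as new.

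Analyticity is known for some singular sets of low codimension, such as triple junctions [KNS]. For harmonic maps, I know of no earlier result giving even $C^2$ regularity of the singular set.

### New results

A *cylinder* is a minimizer that, after a rotation, has the form
$$\Phi(x,y)=\varphi(x/|x|),\qquad (x,y)\in\mathbb R^k\times\mathbb R^m,\quad k\ge3,\quad m\ge1,$$
where the *link* $\varphi:S^{k-1}\to N$ is smooth and nonconstant. The link is *integrable* if every Jacobi field along it is the initial velocity of a smooth family of harmonic maps $S^{k-1}\to N$.

**Theorem A.** Let $n\ge4$ and let $u:\Omega\to S^2$ be a minimizer. There is a relatively closed, $(n-4)$-rectifiable set $\Sigma'$ of locally finite $\mathcal H^{n-4}$ measure such that $\operatorname{sing}u\setminus\Sigma'$ is an embedded real-analytic submanifold of dimension $n-3$.

The same holds for the target $\mathbb{CP}^d$. For the target $S^3$ and $n\ge5$, it holds with both dimensions lowered by one.

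The case $\mathbb{CP}^d$, $d\ge2$, uses the classification of tangent maps in the recent preprint [GGZ]. Theorem A follows from a local result valid for all analytic targets.

**Theorem B.** For every cylinder $\Phi$ there is $\varepsilon>0$ with the following property. Let $u$ be a minimizer in $B_{10}$ with $\|u-\Phi\|_{W^{1,2}(B_{10})}\le\varepsilon$. Assume the no-gap condition:
$$\text{for every }|y|\le3\text{ there is }p(y)\in\mathbb R^k,\ |p(y)|\le1,\text{ with }\Theta_u(p(y),y)\ge\Theta_\Phi(0)-\varepsilon. \tag{1.1}$$
Then, in $\{|x|\le1,\ |y|<1/2\}$:

1. The singular set is the graph of $p$. At each of its points the tangent map is unique and is a cylinder with $m$-dimensional axis and density $\Theta_\Phi(0)$.
2. The function $p$ is $C^\infty$.
3. If $\varphi$ is integrable, then $p$ is real analytic.

There is also an unconditional consequence for every analytic target. Let $\mathcal T$ be the set of points having a cylindrical tangent map with $k=3$ whose link is not null-homotopic. We call its closure in $\Omega$ the *topological singular set*.

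**Theorem C.** Let $n\ge4$ and let $u:\Omega\to N$ be a minimizer. Near each point of a dense, relatively open subset of the topological singular set, that set coincides with $\operatorname{sing}u$ and is a $C^\infty$ submanifold of dimension $n-3$.

### The method

The key idea of [TTV] is that a ratio $v/u$ of two solutions satisfies an equation with weight $u^2$. Schauder theory for that degenerate equation gives the ratio more regularity than division alone would.

Here the denominators are the translation Jacobi fields $\partial_{x_i}\Phi$, which have size $1/r$ with $r=|x|$. Let $g(r,y)$ be the position of the singularity as seen at scale $r$ in the slice $y$. To first order, $-g$ is the ratio of $u-\Phi$ to these fields. We show that
$$\operatorname{div}\big(r^{k-3}(\nabla g-F)\big)=0\quad\text{in }\{r>0\},$$
with $F$ quadratically small. The weight is the volume factor $r^{k-1}$ times the square of the denominator. Stationarity of $u$ supplies exactly the natural boundary condition of [TTV], and the trace $g(0,\cdot)$ parametrizes the singular set. The other Jacobi modes are controlled by a Liouville theorem, again proved by taking ratios.

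We also use Simon's no-gap condition [Si2], a Lyapunov function in the style of Haraux and Jendoubi [HJ], and Angenent's parameter trick [An]. A linearized stationarity condition for isolated singularities appears in [Li].

## 2. Results used

**(F1) Basic theory** ([SU1], [Si4, Chapters 2–3]). Minimizers satisfy the monotonicity formula, and their stress tensor
$$T_{AB}=\tfrac12|Du|^2\delta_{AB}-\partial_Au\cdot\partial_Bu$$
is weakly divergence free. Sequences with bounded energy subconverge in $W^{1,2}_{\rm loc}$ to minimizers, smoothly away from the singular set of the limit. Density is jointly upper semicontinuous in the map and the point, and is positive exactly at singular points.

For a $0$-homogeneous minimizer $\Psi$, the *spine* $\{\Theta_\Psi\ge\Theta_\Psi(0)\}$ is a linear subspace along which $\Psi$ is invariant. Let $\mathcal S_j$ be the set of singular points at which every tangent map has spine of dimension at most $j$. Then $\dim\mathcal S_j\le j$ and $\operatorname{sing}u=\mathcal S_{n-3}$.

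**(F2) Rectifiability** [NV]. The set $\operatorname{sing}u$ is $(n-3)$-rectifiable, with locally finite measure. Fix $\varepsilon_1,\rho_0>0$ and consider the points $z$ such that, for all $\rho\le\rho_0$, the map $u(z+\rho\,\cdot)$ has $L^2(B_1)$ distance at least $\varepsilon_1$ from every $0$-homogeneous map invariant along a $(j+1)$-plane. These points form a $j$-rectifiable set of locally finite $\mathcal H^j$ measure.

**(F3) The Łojasiewicz–Simon inequality** ([Si1], [Si4, §3.14]). Put $S=S^{k-1}$. For $v:S\to N$, let $E(v)=\frac12\int_S|dv|^2$ and let $\tau(v)=(\Delta_Sv)^\top$ be the tension field. For each smooth harmonic $\varphi$ there are $C$ and $\vartheta\in(0,\frac12]$ such that
$$|E(v)-E(\varphi)|^{1-\vartheta}\le C\|\tau(v)\|_{L^2}$$
for all $v$ sufficiently $C^3$-close to $\varphi$. If $\varphi$ is integrable, one can take $\vartheta=\frac12$.

**(F4) Degenerate Schauder estimates** [TTV, Theorems 2.1 and 2.6]. Let
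$$\mathbb H=\{\xi=(r,y):r>0,\ y\in\mathbb R^m\},$$
and let $\nabla$ and $\operatorname{div}$ act in $\xi$. We say that $\operatorname{div}(r^aV)=0$ *naturally* if $\int r^aV\cdot\nabla\zeta=0$ for all test functions $\zeta$, including those that do not vanish on $\{r=0\}$.

Let $a>-1$, $j\ge0$ and $0<\alpha<1$. Suppose $q\in H^1(B_1^+,r^ad\xi)$, $F\in C^{j,\alpha}(B_1^+)$, and $\operatorname{div}(r^a(\nabla q-F))=0$ naturally. Then
$$\|q\|_{C^{j+1,\alpha}(B_{1/2}^+)}\le C\big(\|q\|_{L^2(B_1^+,r^ad\xi)}+\|F\|_{C^{j,\alpha}(B_1^+)}\big),$$
and the $r$-component of $\nabla q-F$ vanishes on $\{r=0\}$.

## 3. The linear problem

Fix a cylinder $\Phi$ and put $a=k-3$. We write $\theta$ for the variable on $S$ and $d$ for differentiation in $\theta$. Let $J$ be the Jacobi operator on $\varphi^*TN$, with the sign for which the second variation is $-\int w\cdot Jw$. The Jacobi operator of $\Phi$ is $r^{-2}\mathcal L$, where
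$$\mathcal L=r^2\Big(\partial_r^2+\frac{k-1}{r}\partial_r+\Delta_y\Big)+J .$$

Write $\partial_{x_i}\Phi=r^{-1}\psi_i(\theta)$. These are Jacobi fields, so $J\psi_i=(k-3)\psi_i$. The $\psi_i$ are linearly independent: if $c\cdot D_x\Phi=0$ with $c\neq0$, then $\Phi(x)=\lim_{t\to\infty}\Phi(x+tc)=\varphi(c/|c|)$ almost everywhere. Hence the matrix $\Gamma_{il}=\int_S\psi_i\cdot\psi_l$ is invertible.

Stability of $\Phi$ and the sharpness of Hardy's inequality imply that every eigenvalue $\lambda$ of $-J$ is at least $-(k-2)^2/4$. Set
$$\gamma(\lambda)=-\frac{k-2}2+\sqrt{\frac{(k-2)^2}4+\lambda}.$$
Fix $\delta_0\in(0,\frac12)$ such that $|\gamma(\lambda)|>\delta_0$ for every eigenvalue $\lambda\ne0$.

**Lemma 3.1 (Liouville theorem).** Let $0<|\sigma|<\delta_0$.

1. Suppose $\mathcal Lw=0$ on $S\times\mathbb H$. Assume $|w|\le Cr^\sigma$ if $\sigma<0$, and $|w|\le C|\xi|^\sigma$ if $\sigma>0$. Then $w=0$.
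2. Suppose $\operatorname{div}(r^a\nabla g)=0$ naturally in $\mathbb H$, and $|\nabla g|\le Cr^\sigma$ with $\sigma<0$. Then $g$ is constant.

*Proof.* (1) Let $c(\xi)$ be the coefficient of $w$ along an eigensection with eigenvalue $\lambda$, and put $\gamma=\gamma(\lambda)$. The functions $c$ and $r^\gamma$ solve the same equation. Their ratio $q=c/r^\gamma$ satisfies
$$\operatorname{div}(r^{a'}\nabla q)=0,\qquad a'=k-1+2\gamma\ge1 .$$
On bounded sets, interior estimates give
$$r^{a'}\big(|\nabla q|^2+r^{-2}q^2\big)\le Cr^{k-3-2\delta_0},$$
which is integrable. Cutting off at $r\sim t$ and letting $t\to0$ shows that $q$ belongs locally to the weighted Sobolev space. It also shows that the equation holds naturally, because the cutoffs have weighted energy $O(t^{a'-1})=O(1)$.

The rescaled estimate (F4) gives
$$\sup_{B_R^+}|\nabla^jq|\le C_jR^{\sigma-\gamma-j}.$$
Thus $q$ is a polynomial, and it vanishes if $\gamma>\sigma$. If $\gamma=0<\sigma$, it is constant, and the bound $|q|\le C|\xi|^\sigma$ makes it zero.

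In the remaining case $\gamma<-\delta_0$, so $q(0,y)=0$. If $r^jq_j(y)$ were the nonzero term of lowest order in $r$, then $j\ge1$ and the equation would give $j(j-1+a')q_j=0$. Hence $q=0$ in this case too.

(2) The function $g$ has locally finite weighted energy, and $|g|\le C(1+|\xi|^{1+\sigma})$. By (F4), $\sup_{B_R^+}|\nabla g|\le CR^\sigma$ for large $R$. Let $R\to\infty$. ∎

### Scale-invariant norms

The *box* at $\xi=(r,y)$ is $S\times B_{r/4}(\xi)$. For a function $v$, let $|v|_j(\xi)$ be the $C^{j,1/2}$ norm of $(\theta,\zeta)\mapsto v(\theta,\xi+r\zeta)$ on $S\times B_{1/4}$.

Our unknowns are pairs $W=(w,g)$, where $w(\theta,\xi)\in T_{\varphi(\theta)}N$ and $g(\xi)\in\mathbb R^k$. For unknowns and for right-hand sides $(f,F)$, put
$$|W|_j=|w|_{j+2}+|\nabla g|_{j+1},\qquad [(f,F)]=|f|_0+|F|_1 .$$
We write $\mathbf LW=(f,F)$ for the system
$$\mathcal Lw=f,\qquad \operatorname{div}\big(r^a(\nabla g-F)\big)=0\ \text{ naturally}.$$
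The system and the norms are compatible with translations in $y$ and with the dilations $W\mapsto(w(\theta,\rho\xi),\rho^{-1}g(\rho\xi))$. Let $Q_R(y)=(0,R)\times B_R^m(y)$ and $Q_R=Q_R(0)$.

**Lemma 3.2.** For $0<\delta<\delta_0$ there is $\omega_0(\delta)>0$ with the following property. Let $\ell\ge1$, and let $Z$ be a smooth solution of $\mathbf LZ=(f,F)$ in $Q_2$. Suppose that, on $Q_1$,
$$\sup r^\delta|Z|_0<\infty,\qquad |Z|_0\le Ar^{-\ell},\qquad [(f,F)]\le\omega_0|Z|_0+Ar^{-\delta}.$$
Then $|Z|_0\le C(\delta,\ell)Ar^{-\delta}$ on $Q_{1/2}$.

*Proof.* We first claim that there is $K=K(\delta)$ such that every solution satisfies
$$\rho^\delta|Z|_0(\rho,y)\le\frac14\sup_{Q_{K\rho}(y)}r^\delta|Z|_0+K\sup_{Q_{K\rho}(y)}r^\delta[(f,F)]. \tag{3.1}$$
Otherwise, rescaling and normalizing gives solutions $Z_i=(w_i,g_i)$ with $g_i(1,0)=0$ and
$$\sup_{Q_i}r^\delta|Z_i|_0=1,\qquad |Z_i|_0(1,0)>\tfrac14,\qquad \sup_{Q_i}r^\delta[(f_i,F_i)]\le\tfrac1i .$$
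A subsequence converges in $C^2_{\rm loc}$. The natural boundary condition passes to the limit by dominated convergence, so the limit is zero by Lemma 3.1. Interior Schauder estimates then give $|Z_i|_0(1,0)\to0$, a contradiction.

Take $\omega_0=1/(8K)$ and set
$$M=\sup_{Q_1}(1-|y|)^\ell r^\delta|Z|_0<\infty .$$
Choose $c>0$ with $(1-c)^{-\ell}=2$. At points where $Kr\le c(1-|y|)$, inequality (3.1) bounds the quantity in this supremum by
$$2\big(\tfrac14+K\omega_0\big)M+KA=\tfrac34M+KA .$$
At all other points it is at most $A(K/c)^\ell$. Hence $M\le CA$. ∎

## 4. The degenerate system

Let $u$ satisfy the hypotheses of Theorem B, and fix a choice of the points $p(y)$. No continuity of $p$ is assumed. Put
$$u_{y,\rho}(z)=u\big((p(y),y)+\rho z\big).$$
For $|y|\le2$ and $\rho\le1$, these maps have uniformly bounded energy on $B_5$.

We use a small parameter $\eta$, and always take $\varepsilon\le\eta$. The symbol $\omega$ denotes quantities that tend to zero with $\eta$. **Constants and exponents below are independent of $u$, $\eta$ and $\varepsilon$, once $\eta$ is small.**

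Call $(r,y)$, with $0<r\le1$ and $|y|\le2$, *good* if
$$\|u_{y,\rho}-\Phi\|_{L^2(B_4)}\le\eta\quad\text{for all }\rho\in[r,1].$$
By (F1), the singular points of these maps in $B_3$ lie in $\{|x|\le\omega\}$. On $B_3\cap\{|x|\ge1/10\}$, the maps are bounded in every $C^j$ and are $\omega$-close to $\Phi$ in any fixed $C^j$.

**Lemma 4.1.** There is $c_0>0$ such that the following hold at every good point $\xi=(r,y)$.

1. If $(x',y')$ is singular, $|x'|\le1$ and $|y'-y|\le r$, then $|x'-p(y)|\le\omega r$.
2. For $(r',y')\in B_{r/2}(\xi)$ there is exactly one point $g(r',y')$ within distance $c_0r'$ of $p(y')$ such that
$$U(\theta,r',y')=u\big(g(r',y')+r'\theta,\,y'\big)\quad\text{satisfies}\quad\int_S(U-\varphi)\cdot\psi_i=0\quad(1\le i\le k). \tag{4.1}$$
3. Let $w$ be the projection of $U-\varphi$ onto $T_\varphi N$. Then $W=(w,g)$ is smooth, $|g-p(y)|\le\omega r$ on $B_{r/2}(\xi)$, and
$$|W|_2(\xi)\le\omega,\qquad |W|_j(\xi)\le C_j\ \text{ for all }j. \tag{4.2}$$

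*Proof.* Put $\rho=\max\{r,|x'-p(y)|\}$. Since $u$ is close to $\Phi$, both $x'$ and $p(y)$ are small, so $\rho\le1$. Goodness at scale $\rho$ gives $|x'-p(y)|\le\omega\rho$. Hence $\rho=r$, which proves (1).

The map
$$x\mapsto\Big(\int_S\big(\Phi(x+\theta,0)-\varphi\big)\cdot\psi_i\Big)_{i=1}^k$$
vanishes at $0$ and has derivative $\Gamma$ there. Apply the implicit function theorem to its perturbation obtained from $u_{y,r}$. For a small fixed $c_0$, it gives a unique solution of (4.1) within $2c_0r'$ of $p(y)$, with the bounds in (3). By (1), this is also the unique solution within $c_0r'$ of $p(y')$. ∎

In particular, the definitions of $W$ on overlapping boxes agree.

**Lemma 4.2.** Fix a small $\eta$. Consider a sequence of maps with $\varepsilon_i\to0$, and good points $(r_i,y_i)$. The rescaled maps at these points subconverge to a $0$-homogeneous map of the form $\Psi(x,y)=\Psi_0(x-Py)$ with $P$ linear. Along that subsequence,
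$$\nabla_yg_i(r_i,y_i)\to P,\qquad r_i|\nabla_yW_i|_0(r_i,y_i)\to0 .$$

*Proof.* If $r_i$ stays away from zero, the limit is $\Phi$. If $r_i\to0$, monotonicity and (1.1) show that the limit $\Psi$ has energy ratio $\Theta_\Phi(0)$ on every ball centered at the origin. It is therefore homogeneous.

By (1.1), Lemma 4.1(1) and upper semicontinuity, the spine of $\Psi$ projects onto $\mathbb R^m$. Inside $B_3$ the spine lies in $\{|x|\le\omega\}$, so it is the graph of a small linear map $P$.

For $\Psi$, uniqueness in (4.1) shows that $g=Py+rg_0$ for a constant $g_0$, and that $w$ is independent of $\xi$. Smooth convergence gives the last assertions. ∎

### The equation for $w$

Near $\varphi(\theta)$, the manifold $N$ is an analytic graph over its tangent space. Thus $U=\varphi+w+O(|w|^2)$ is an analytic function of $(\theta,w)$, and (4.1) says that $w\perp\psi_i$ in $L^2(S)$.

We use indices $i,l$ for $x$ and $c$ for $y$, and sum over repeated indices. The coordinates $x=g(r,y)+r\theta$ have Jacobian $r^{k-1}(1+\theta\cdot g_r)$, and
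$$\varrho_i:=\frac{\partial r}{\partial x_i}=\frac{\theta_i}{1+\theta\cdot g_r},\qquad \frac{\partial r}{\partial y_c}=-\frac{\theta\cdot g_{y_c}}{1+\theta\cdot g_r}.$$
With $\top$ denoting projection onto $T_\theta S$, the chain rule gives
$$ru_{x_i}=\varrho_i\,rU_r+dU\big((e_i-\varrho_ig_r)^\top\big),\qquad ru_{y_c}=rU_{y_c}-g^l_{y_c}\,ru_{x_l}. \tag{4.3}$$
Hence $rDu$ is an analytic function of $\theta$ and the *first jet*
$$(w,\ dw,\ r\nabla w,\ \nabla g).$$
Likewise $r^2D^2u$ is an analytic function of $\theta$ and the *second jet*, which consists of the first jet and its derivatives under $d$ and $r\nabla$.

Multiply the harmonic map equation by $r^2$ and project it onto $T_\varphi N$. Its linearization at $W=0$ is $\mathcal L(w-r^{-1}g^l\psi_l)$. Since the $\psi_l$ are eigensections of $J$, projection onto their $L^2(S)$-orthogonal complement gives
$$\mathcal Lw=f(W). \tag{4.4}$$
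Here $f(W)$ is the projection of an analytic function of $\theta$ and the second jet that vanishes to second order at the zero jet.

### The equation for $g$

Suppose that $(r,y)$ is good for $t\le r\le1$ and all $y$ in a ball. Take a test function $\zeta(r,y)$ vanishing near $r=1$ and near the boundary of the ball. Extend it by $\zeta(t,y)$ inside the core $\{|x-g(t,y)|<t\}$. Testing stationarity with the Lipschitz field $\zeta e_i$ gives
$$\int_{r>t}\mathcal J_i\cdot\nabla\zeta\,d\xi+\int\mathcal K_{t,i}\cdot\nabla_y\zeta(t,y)\,dy=0, \tag{4.5}$$
where
$$\mathcal J_i^r=r^{k-1}\int_S\big(T_{il}\theta_l-T_{ic}\,\theta\cdot g_{y_c}\big),\qquad \mathcal J_i^c=r^{k-1}\int_ST_{ic}(1+\theta\cdot g_r),$$
$$\mathcal K^c_{t,i}(y)=\int_{|x-g(t,y)|<t}T_{ic}\,dx .$$
By monotonicity,
$$\int_{B_t^m(y)}|\mathcal K_t|\le Ct^{n-2}=Ct^{m+a+1}. \tag{4.6}$$
If all scales are good, the second term of (4.5) tends to zero with $t$. In that case $\int\mathcal J_i\cdot\nabla\zeta=0$, including for $\zeta$ that do not vanish at $r=0$. For $u=\Phi$, this identity gives the balancing condition $\int_S|d\varphi|^2\theta_i=0$.

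Expanding (4.3), we find, up to quadratic terms,
$$r^2T_{il}\theta_l=\tfrac12|d\varphi|^2\theta_i+\theta_i\,d\varphi\cdot dw-\psi_i\cdot(rw_r-g_r^l\psi_l),$$
$$r^2T_{ic}=-\psi_i\cdot(rw_{y_c}-g_{y_c}^l\psi_l).$$
The constant term integrates to zero by balancing. The terms linear in $w$ also integrate to zero, because $w\perp\psi_i$ and
$$\int_S\theta_i\,d\varphi\cdot dw=-\int_S(\theta_i\Delta_S\varphi+\psi_i)\cdot w=0 .$$
Here we used that $\Delta_S\varphi$ is normal to $N$. Therefore
$$\Gamma^{-1}\mathcal J=r^a\big(\nabla g-F(W)\big), \tag{4.7}$$
where $F(W)$ is the integral over $S$ of an analytic function of $\theta$ and the first jet, vanishing to second order at the zero jet.

Put $G(W)=(f(W),F(W))$. Wherever all scales are good, we have shown that
$$\mathbf LW=G(W). \tag{4.8}$$
The map $G$ commutes with dilations and with translations in $y$. On each box it is analytic near zero, from the norm $|\cdot|_0$ to the norm $[\,\cdot\,]$. In particular,
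$$[G(W_1)-G(W_2)]\le C\big(|W_1|_0+|W_2|_0\big)|W_1-W_2|_0 . \tag{4.9}$$

## 5. All scales are good

### 5.1. Tangential decay

We first need an estimate that applies when goodness is known only down to a scale $s$. Put $\beta=\delta_0/4$.

**Lemma 5.1.** Let $s\ge0$ and $0<R\le1/8$. Suppose $(r,y)$ is good whenever $r\in(0,1]$, $r\ge s$ and $|y-y_0|<8R$. For these $r$,
$$r|\nabla_yW|_0(r,y_0)\le C\big((r/R)^\beta+(s/r)^\beta\big).$$

*Proof.* By (4.2), we may assume $4s\le r<R/2$. Translate and dilate so that $y_0=0$ and $R=1$.

We construct $W^s$ on $Q_4$, equal to $W$ for $r\ge3s$, such that
$$|W^s|_2\le C\omega,\qquad \mathbf LW^s=G(W^s)+e,\qquad [e]\le C\,\mathbf 1_{\{r\le4s\}}. \tag{5.1}$$
For $s=0$, take $W^s=W$. For $s>0$, let $\chi(r)$ be a cutoff at scale $s$ that is zero for $r\le2s$ and one for $r\ge3s$. Set
$$W^s=\big(\chi w,\ \chi g+(1-\chi)g(s,\cdot)\big).$$
The bound on $W^s$ and the first equation in (5.1) follow from (4.2) and (4.4). For the second equation we must truncate $\mathcal J$ while keeping it divergence free.

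By (4.5), $\operatorname{div}\mathcal J=0$ for $r>s$, and $\mathcal J^r(s,\cdot)=-\operatorname{div}_y\mathcal K_s$. Let $\kappa_s$ be a standard mollifier on $\mathbb R^m$ at scale $s$, and define
$$H(r,y)=(\mathcal K_s*\kappa_s)(y)-\int_{\mathbb R^m}\!\int_0^1\mathcal J^r(s,y-tz)\,z\,\kappa_s(z)\,dt\,dz+\int_s^r\mathcal J^y(\rho,y)\,d\rho .$$
The divergence of the double integral is $\mathcal J^r(s,\cdot)-\mathcal J^r(s,\cdot)*\kappa_s$. It follows that $\mathcal J=(-\operatorname{div}_yH,\partial_rH)$. By (4.2) and (4.6),
$$|\nabla^jH|\le C_js^{a+1-j}\qquad\text{for }s\le r\le4s .$$
The field $\mathcal J^s=(-\operatorname{div}_y(\chi H),\partial_r(\chi H))$ is divergence free. It vanishes for $r\le2s$, equals $\mathcal J$ for $r\ge3s$, and satisfies $|r^{-a}\mathcal J^s|_1\le C$. Together with (4.7), this proves (5.1).

Now let $\delta=2\beta$, $|h|\le1$, and $Z(r,y)=W^s(r,y+h)-W^s(r,y)$. Then $|Z|_0\le C\min\{1,|h|/r\}$. By (4.9) and (5.1), $Z$ solves the linear system with a right-hand side bounded by $C\omega|Z|_0+Cs^\delta r^{-\delta}$. For small $\eta$, Lemma 3.2 gives
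$$|Z|_0(r,0)\le C(|h|+s^\delta)r^{-\delta}.$$
For $r\ge4s$, Taylor's formula gives $|Z-h\cdot\nabla_yW|_0\le C|h|^2/r^2$. Taking $|h|=tr$ with $0<t\le1$, we obtain
$$r|\nabla_yW|_0(r,0)\le Ct^{-1}\big(r^{1-\delta}+(s/r)^\delta\big)+Ct .$$
Choose $t=\frac12(r^\beta+(s/r)^\beta)$. ∎

### 5.2. Radial variation

Fix $y_0$ and $0\le s<1$. Suppose that, for all $r\in[s,1]\cap(0,1]$, the point $(r,y_0)$ is good and
$$r|\nabla_yW|_0(r,y_0)\le Cb(r),\qquad b(r)=r^{\beta/2}+(s/r)^{\beta/2}. \tag{5.2}$$
Put $P(r)=\nabla_yg(r,y_0)$ and $P_*=P(\sqrt s)$, interpreted as a limit when $s=0$. Since $|rP'|\le Cb$, integration from $\sqrt s$ gives $|P(r)-P_*|\le Cb(r)$.

Let $\Pi$ be the graph of $P_*$. The derivative of $u$ along $(P_*h,h)\in\Pi$ equals
$$h\cdot\nabla_yU+\big((P_*-\nabla_yg)h\big)\cdot D_xu. \tag{5.3}$$
For $|h|\le1$, on the image of the box at $(r,y_0)$, this is $O(b/r)$ and its gradient is $O(b/r^2)$.

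Choose a rotation $O$ taking $\{0\}\times\mathbb R^m$ to $\Pi$, with $|O-I|\le C|P_*|\le C\omega$. Define
$$v(t,\theta)=u\big((p(y_0),y_0)+e^{-t}O(\theta,0)\big),\qquad r=e^{-t}.$$
These spheres lie in the images of the corresponding boxes. The map $v(t)$ is $\omega$-close to $\varphi$ in $C^3$, and all derivatives of $v$ are bounded. Splitting the Laplacian along $\Pi$ and $\Pi^\perp$ gives
$$v_{tt}^\top-(k-2)v_t+\tau(v)=O(b), \tag{5.4}$$
where $\top$ now denotes projection onto $T_vN$.

Write $\tau=\tau(v)$, and use $L^2(S)$ norms and inner products. From (5.4),
$$\frac d{dt}\Big(E(v)-\tfrac12\|v_t\|^2\Big)\le-\tfrac12\|v_t\|^2+Cb^2 .$$
The normal parts of $\Delta_Sv$ and $v_{tt}$ are $O(1)$ and $O(|v_t|^2)$, respectively. Since $\langle\tau,v_t\rangle=-\langle dv,dv_t\rangle$, we also have
$$\frac d{dt}\langle\tau,v_t\rangle=-\|dv_t\|^2+\langle\Delta_Sv,v_{tt}\rangle\le-\tfrac12\|\tau\|^2+C\|v_t\|^2+Cb^2 .$$

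Let $t_*=-\log\sqrt s\in(0,\infty]$ and $\mu=\|v_t\|+\|\tau\|+b$. For a small $c_1$ and a large $C_1$, the function
$$\mathcal E(t)=E(v)-E(\varphi)-\tfrac12\|v_t\|^2+c_1\langle\tau,v_t\rangle-C_1\int_{t_*}^tb^2$$
satisfies
$$\mathcal E'\le-c\mu^2,\qquad |\mathcal E|^{1-\vartheta}\le C\mu. \tag{5.5}$$
The second inequality follows from (F3), the boundedness of $\mu$, and $\big|\int_{t_*}^tb^2\big|\le Cb^2$.

The function $\mathcal E$ is strictly decreasing, so it vanishes at most once. Elsewhere, (5.5) gives $(\operatorname{sgn}\mathcal E\,|\mathcal E|^\vartheta)'\le-c\mu$. Therefore
$$\int_{t_1}^{t_2}\mu\,dt\le C\big(|\mathcal E(t_1)|^\vartheta+|\mathcal E(t_2)|^\vartheta\big)\le C\big(\mu(t_1)+\mu(t_2)\big)^{\vartheta/(1-\vartheta)}. \tag{5.6}$$

### 5.3. Closing the induction on scales

**Proposition 5.2.** Fix a small $\eta$. If $\varepsilon$ is small enough, every $(r,y)$ with $0<r\le1$ and $|y|\le1+r^{1/4}$ is good.

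*Proof.* Let $s_0$ be the infimum of the numbers $\sigma>0$ for which the assertion holds for all $r\ge\sigma$. Since $u\to\Phi$ and $\sup|p|\to0$ as $\varepsilon\to0$, we have $s_0\to0$.

Suppose that $s_0>0$ along a sequence with $\varepsilon\to0$. All terms $o(1)$ below refer to this sequence. There is a point $(r_0,y_0)$ that is not good, with
$$s_0/2\le r_0\le s_0,\qquad |y_0|\le1+s_0^{1/4}.$$
Put $s=2s_0$. Given $r\in[s,1]$, let $s'=\max\{s,r^2\}$. Then
$$(s')^{1/4}-s_0^{1/4}\ge(1-2^{-1/4})\sqrt r>\sqrt r/10 .$$
So Lemma 5.1 applies at $y_0$, with lower scale $s'$ and $R=\sqrt r/80$. This gives (5.2).

By Lemma 4.2, uniformly for $r\in[s,1]$,
$$|rP'(r)|+\|v_t\|+\|v_{tt}\|=o(1).$$
Since $P(1)=o(1)$, it follows that
$$\sup_{[s,1]}|P|\le o(1)+C\int_s^1\min\{o(1),b(r)\}\,\frac{dr}r=o(1).$$
In particular, $O\to I$ and $v(0)\to\varphi$.

Equation (5.4) gives $\mu\le o(1)+Cb$. Apply (5.6) on $[A,\log(1/s)-A]$, for a fixed $A$, and use $\|v_t\|=o(1)$ on the two remaining intervals. We obtain
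$$\int_0^{\log(1/s)}\|v_t\|\,dt\le2A\,o(1)+C\big(o(1)+e^{-\beta A/2}\big)^{\vartheta/(1-\vartheta)} .$$
As $A$ is arbitrary, $v(t)\to\varphi$ in $L^2(S)$, uniformly in $t$.

Thus every limit in Lemma 4.2 at points $(r,y_0)$, $r\in[s,1]$, has $P=0$ and link $\varphi$. Consequently,
$$\sup_{s\le r\le1}\|u_{y_0,r}-\Phi\|_{L^2(B_4)}\to0 .$$
Since $\Phi$ is homogeneous, the same holds for $s/4\le r\le1$. Hence $(r_0,y_0)$ is eventually good, a contradiction. ∎

### 5.4. Proof of Theorem B(1)

By Proposition 5.2 and Lemma 4.1, the singular set in $\{|x|\le1,\ |y|\le1\}$ is the graph of $p=g(0,\cdot)$. The system (4.8) holds in $Q_1$. Lemma 5.1 with $s=0$ gives
$$r|\nabla_yW|_0\le Cr^\beta\qquad(|y|\le3/4). \tag{5.7}$$
In particular $|\nabla\nabla_yg|\le Cr^{\beta-1}$. Thus $\nabla_yg$ is $C^\beta$ up to $r=0$, and $p\in C^{1,\beta}$.

For $|y_0|\le2/3$, apply §5.2 with $s=0$. Now $P_*=\nabla_y p(y_0)$, and (5.3) gives
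$$|D_\Pi u|\le Cr^{-1}(r+|y-y_0|)^\beta. \tag{5.8}$$
Hence every tangent map at $(p(y_0),y_0)$ is invariant along $\Pi$.

By (5.6), $\int_0^\infty\mu<\infty$. So $v(t)$ converges in $L^2$, and therefore smoothly, to a harmonic map $\varphi_{y_0}$. By (F3), $E(\varphi_{y_0})=E(\varphi)$. The tangent map is thus a unique cylinder $\Phi_{y_0}$, and its density is $\Theta_\Phi(0)$. ∎

## 6. Smoothness: proof of Theorem B(2)

Fix $j\ge1$ and put $\delta=\delta_0/(j+1)$. We first prove that $p\in C^j$ when $\eta$ and $\varepsilon$ are small depending also on $j$. We claim that, near each boundary point $(0,y_0)$ with $|y_0|<1/2$,
$$|\nabla_y^iW|_0\le Cr^{-i\delta}\qquad(0\le i\le j). \tag{6.1}$$
The case $i=0$ is (4.2). Suppose the claim holds through order $i<j$. For a multi-index $\nu$ of length $i$ and a small $h$, set
$$Z=\frac{\partial_y^\nu W(r,y+h)-\partial_y^\nu W(r,y)}{|h|}.$$
We may differentiate (4.8) $i$ times in $y$, including its natural boundary condition, because the bounds (6.1) are integrable in $r$.

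For $i\ge1$, the expression $\partial_y^\nu G(W)$ is $G'(W)\partial_y^\nu W$ plus multilinear terms in lower derivatives whose orders add up to $i$. Therefore $\mathbf LZ=(f,F)$ with
$$[(f,F)]\le C\omega|Z|_0+C'r^{-(i+1)\delta},$$
where $C'$ is independent of $h$. For $i=0$, this follows directly from (4.9).

By (4.2), $|Z|_0\le Cr^{-i-1}$. For each fixed $h$, the inductive hypothesis gives $\sup r^{(i+1)\delta}|Z|_0<\infty$. After a dilation, Lemma 3.2 applies with exponent $(i+1)\delta$, provided $\eta$ is small. Letting $h\to0$ proves (6.1) at order $i+1$ on a smaller neighborhood.

In particular, $|\partial_r\nabla_y^ig|\le Cr^{-\delta_0}$ for $i\le j$. So $g(r,\cdot)\to p$ in $C^j_{\rm loc}$.

It remains to remove the dependence of $\varepsilon$ on $j$. Fix $\varepsilon$ as in §5 and take any point of the singular graph. The graph is $C^1$, is tangent to the axis of $\Phi_{y_0}$, and has constant density. After a rotation, sufficiently small rescalings of $u$ therefore satisfy the hypotheses of Theorem B relative to $\Phi_{y_0}$, with any prescribed $\varepsilon$.

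Applying the preceding argument to $\Phi_{y_0}$ shows that the graph is $C^j$ near this point. The point and $j$ were arbitrary, so $p\in C^\infty$. ∎

## 7. Analyticity: proof of Theorem B(3)

Assume that $\varphi$ is integrable.

### 7.1. A Hölder estimate

Now $\vartheta=\frac12$. Take $s=0$ in §5.2. Since $\mu$ is integrable, (5.5) shows that $\mathcal E$ decreases to zero and that $\mathcal E'\le-c\mathcal E$. By (5.6),
$$\|v(t)-\varphi_{y_0}\|_{L^2}\le Ce^{-ct},$$
uniformly for $|y_0|\le2/3$.

Interpolation and (5.8) give $|u_{y_0,r}-\Phi_{y_0}|\le Cr^{\alpha_1}$ on $\{1/2\le|x|\le2,\ y=0\}$, for some $\alpha_1>0$. Equation (4.1) is uniformly nondegenerate. Comparing it for $u$ and for $\Phi_{y_0}$, we get
$$|g(r,y_0)-p(y_0)-rg_0|\le Cr^{1+\alpha_1},\qquad |w(\cdot,r,y_0)-w_0|\le Cr^{\alpha_1},$$
where $g_0$ and $w_0$ depend on $y_0$ but not on $r$.

Interpolating with (4.2) in the variable $r$ gives power decay of $rw_r$ and $rg_{rr}$. Combine this with (5.7) and interpolate once more on boxes. We obtain $\alpha\in(0,\delta_0)$, independent of small $\eta$, such that
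$$r|\nabla W|_j\le C_jr^{2\alpha}\qquad(|y|\le1/2,\ j\ge0). \tag{7.1}$$

### 7.2. An estimate in a Banach algebra

Define
$$\|v\|_j=\sup_\xi\big(|v|_j(\xi)+r^{1-\alpha}|\nabla v|_j(\xi)\big).$$
Let $\mathcal C_j$ be the Banach space of functions with finite norm that are supported in $S\times\overline{Q_1}$. We use the same notation for sections and for vector fields on $\mathbb H$.

These norms are submultiplicative up to a constant. The operators $d$ and $r\nabla$ are bounded from $\mathcal C_{j+1}$ to $\mathcal C_j$. Elements of $\mathcal C_j$ are $C^\alpha$ up to $r=0$, with values in $C^{j,1/2}(S)$.

Let $X$ be the space of pairs $Z=(w,g)$ supported in $\overline{Q_1}$ with finite norm $\|w\|_2+\|\nabla g\|_1$. Let $\mathcal N\subset\mathcal C_1$ be the closed subspace of fields $V(\xi)$ with $\operatorname{div}(r^aV)=0$ naturally. Put
$$Y=\mathcal C_0\times(\mathcal C_1/\mathcal N).$$
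We regard $\mathbf L$ as the bounded operator $X\to Y$ given by $Z\mapsto(\mathcal Lw,\nabla g+\mathcal N)$.

**Lemma 7.1.** $\|Z\|_X\le C\|\mathbf LZ\|_Y$ for all $Z\in X$.

*Proof. The component $g$.* Suppose $\nabla g-F\in\mathcal N$. Testing with $g$ and using Poincaré's inequality in $y$ gives $\|g\|_{L^2(r^ad\xi)}\le C\sup|F|$. By (F4),
$$\|\nabla g\|_{C^\alpha}\le C\|F\|_1,$$
and $(\nabla g-F)(0,y)$ has zero $r$-component.

For a fixed $y$, we may therefore subtract the constants $\nabla g(0,y)$ from $\nabla g$ and $F(0,y)$ from $F$ without changing the equation. Near $(r,y)$, both differences are $O(r^\alpha\|F\|_1)$. Interior Schauder estimates give $r|\nabla^2g|_1\le Cr^\alpha\|F\|_1$. Thus $\|\nabla g\|_1\le C\|F\|_1$, and we take the infimum over $F$.

*The component $w$.* Suppose that $\|w_i\|_2=1$ while $f_i=\mathcal Lw_i$ tends to zero in $\mathcal C_0$. Because of the support condition, integration in $r$ shows that the second term of the norm controls the first. So there are points $(r_i,y_i)$ with
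$$r_i^{1-\alpha}|\nabla w_i|_2(r_i,y_i)\ge c>0 .$$
Letting $r\to0$ in the equation gives $Jw_i(\cdot,0,y_i)=f_i(\cdot,0,y_i)$. Define
$$\tilde w_i(\theta,r,y)=r_i^{-\alpha}\big(w_i(\theta,r_ir,y_i+r_iy)-w_i(\theta,0,y_i)\big),$$
and define $\tilde f_i$ in the same way. Then $\mathcal L\tilde w_i=\tilde f_i$ and $|\tilde w_i|\le C|\xi|^\alpha$. Both $\tilde f_i$ and $\nabla\tilde f_i$ tend to zero in $C^{0,1/2}_{\rm loc}$.

By interior estimates and Lemma 3.1, $\tilde w_i\to0$ locally uniformly. Schauder estimates for the equation and its first $\xi$-derivatives then give $|\nabla\tilde w_i|_2(1,0)\to0$, a contradiction. ∎

The operator $\mathbf L$ need not be onto. The following lemma replaces the implicit function theorem.

**Lemma 7.2.** Let $X,Y$ be Banach spaces and let $\mathcal F:X\times\mathbb R^m\to Y$ be analytic near zero, with $\mathcal F(0,0)=0$. Suppose that $\mathcal A=D_Z\mathcal F(0,0)$ satisfies $\|Z\|\le C\|\mathcal AZ\|$. If $\mathcal F(Z(h),h)=0$ for small $h$ and $Z(h)\to Z(0)=0$ as $h\to0$, then $Z(h)$ is analytic near $h=0$.

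*Proof.* Write $\mathcal F=\mathcal AZ-R(Z,h)$. Then $R=O(|h|+\|Z\|^2)$, and its Lipschitz constant in $Z$ is $O(|h|+\|Z\|)$. So $Z(h)=O(|h|)$, and small solutions are unique.

Suppose that $Z(h)=P_j(h)+O(|h|^{j+1})$ with $P_j$ a polynomial of degree at most $j$. This holds with $P_0=0$. Then
$$\mathcal AZ(h)=R(P_j(h),h)+O(|h|^{j+2})=Q(h)+O(|h|^{j+2}),$$
where $Q$ is a polynomial of degree at most $j+1$.

The range $\mathcal AX$ is closed. The image of $Q$ in $Y/\mathcal AX$ is $O(|h|^{j+2})$, so it is zero. We may therefore take $P_{j+1}=\mathcal A^{-1}Q$. By induction, we obtain a formal power series solution.

Let $R_{il}$ be the multilinear Taylor coefficients of $R$, of degree $i$ in $Z$ and $l$ in $h$. By induction, the norms of the homogeneous terms of the formal solution are bounded by the Taylor coefficients of the solution $z(t)$, $z(0)=0$, of
$$z=C\sum_{i,l}\|R_{il}\|z^it^l .$$
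Since $R_{00}=R_{10}=0$, the scalar implicit function theorem shows that $z(t)$ is analytic. Hence the formal series converges. Its sum solves the equation, and equals $Z(h)$ by uniqueness. ∎

### 7.3. The parameter argument

Fix $y_0$ with $|y_0|<1/2$ and translate it to zero. By (4.2) and (7.1), after a dilation we have
$$\|w\|_2+\|\nabla g\|_1\le C\omega,$$
where the suprema are taken over $Q_2$.

Let $\chi$ be smooth, compactly supported in $[0,1)\times B_1^m$, and equal to one near the origin. For small $h\in\mathbb R^m$, put
$$\Xi_h(r,y)=\big(r,\,y+\chi(r,y)h\big),\qquad Z(h)=W\circ\Xi_h-W .$$
Then $Z(h)\to0$ in $X$ as $h\to0$. Indeed, on $\{r\le r_1\}$, estimate (7.1) gives $r^{1-\alpha}|\nabla Z(h)|_0\le Cr_1^\alpha$ uniformly in $h$. On $\{r\ge r_1\}$ the convergence is smooth. The support condition controls the remaining part of the norm.

Let $M_h$ be the Jacobian matrix of $\Xi_h$, and put $\nabla^h=M_h^{-T}\nabla$. A superscript $h$ on an operator means that every $\nabla$ in it is replaced by $\nabla^h$. For $Z\in X$, write $W+Z=(\hat w,\hat g)$ and define $\mathcal F=(\mathcal F_1,\mathcal F_2)$ by
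$$\mathcal F_1(Z,h)=\mathcal L^h\hat w-f^h(W+Z),$$
$$\mathcal F_2(Z,h)=(\det M_h)M_h^{-1}\big(\nabla^h\hat g-F^h(W+Z)\big)-\big(\nabla g-F(W)\big)\pmod{\mathcal N}.$$
Both expressions are supported in $\overline{Q_1}$. Since $\Xi_h$ preserves $r$, a change of variables in (4.8) gives $\mathcal F(Z(h),h)=0$.

The entries of $M_h^{\pm1}$ are smooth up to $r=0$ and analytic in $h$. The nonlinearities are convergent power series in the jets, followed by bounded linear operations in $\theta$. By the algebra property, $\mathcal F:X\times\mathbb R^m\to Y$ is analytic near zero. Moreover,
$$D_Z\mathcal F(0,0)=\mathbf L-G'(W),\qquad \|G'(W)\|\le C\omega .$$
For small $\eta$, this operator is bounded below by Lemma 7.1. Lemma 7.2 shows that $Z(h)$ is analytic.

Evaluation of the second component at $\xi=0$ is a bounded linear map on $X$, and it sends $Z(h)$ to $p(h)-p(0)$. Hence $p$ is analytic. This completes the proof of Theorem B. ∎

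## 8. Proofs of Theorems A and C

### Proof of Theorem A

Take $k=3$ for the targets $S^2$ and $\mathbb{CP}^d$, and $k=4$ for $S^3$. Put $m=n-k$. By (F1), and by [SU2] for $S^3$, a nonconstant homogeneous minimizer has spine of dimension at most $m$. If the dimension is $m$, it is a cylinder whose restriction to $\mathbb R^k$ is minimizing. The possible links are known.

- For $S^2$, the link is an isometry [BCL]. Its Jacobi fields are the conformal fields, which are generated by Möbius transformations.
- For $S^3$, the link is an isometry [Na]. Its Jacobi fields are the Killing fields, which are generated by rotations.
- For $\mathbb{CP}^d$, normalized to have holomorphic sectional curvature one, the link is an isometric embedding [GGZ, Theorem 1.1]. By the Gauss equation its image is a projective line, and after a reflection of the domain it is holomorphic. Its Jacobi fields are the holomorphic sections of $\mathcal O(2)\oplus\mathcal O(1)^{d-1}$. They form a space of complex dimension $2d+1$, which is the dimension of the manifold of holomorphic maps of degree one.

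For each target, these links are therefore integrable, homotopically nontrivial, and of equal energy.

Any minimizer $u$ sufficiently close to one of these cylinders $\Phi$ automatically satisfies (1.1). Indeed, $u(\cdot,y)|_S$ is homotopic to $\varphi$, so every slice $B_1^k\times\{y\}$ with $|y|\le3$ contains a singular point. Since $\dim\mathcal S_{m-1}\le m-1$, for almost every $y$ that point lies outside $\mathcal S_{m-1}$. Its density is then $\Theta_\Phi(0)$. Upper semicontinuity gives (1.1) for every $y$.

Put $\Sigma'=\mathcal S_{m-1}$. At every point of $\operatorname{sing}u\setminus\Sigma'$, Theorem B applies to a rescaling of $u$. Hence this set is relatively open in $\operatorname{sing}u$ and is an analytic $m$-manifold. In particular, $\Sigma'$ is relatively closed.

On each compact subset of $\Omega$, the set $\Sigma'$ is contained in one of the sets in (F2) with $j=m-1$. Otherwise, rescalings at points of $\Sigma'$ would converge to a singular homogeneous minimizer invariant along an $m$-plane. This limit is one of the cylinders above. Theorem B would then show that those points are eventually outside $\Sigma'$, a contradiction. The remaining assertions follow from (F2). ∎

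### Proof of Theorem C

Put $k=3$ and $m=n-3$. Let $B\subset\Omega$ be an open ball meeting $\mathcal T$. It suffices to find a point of $\mathcal T\cap B$ near which the conclusion holds.

The infimum of $\Theta_u$ on $\mathcal T\cap B$ is attained. To see this, take a minimizing sequence. After rotations, the corresponding cylinders subconverge by (F1), and their links converge smoothly. By (F3), the energies of the links are eventually constant.

Let $z_0$ attain the infimum. Rescale at $z_0$ so that $u$ is close to a cylindrical tangent map $\Phi$ with nontrivial link, and so that $B_{10}$ corresponds to a subset of $B$.

By (F2) and the area formula, almost every slice $\overline{B_1^3}\times\{y\}$ has the following properties:

- it contains finitely many singular points;
- none of these points belongs to $\mathcal S_{m-1}$;
- at each of them, $\operatorname{sing}u$ has an approximate tangent plane transverse to the slice.

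Each such point has a cylindrical tangent map. Limits of singular points are singular, so the axis of this cylinder contains the approximate tangent plane and therefore equals it. By transversality and smooth convergence, the restriction of $u$ to a suitable small sphere in the slice is null-homotopic exactly when the link of that tangent map is.

These restrictions cannot all be null-homotopic, because $u(\cdot,y)|_{S^2}$ would then extend continuously to the ball. So almost every slice with $|y|\le3$ contains a point of $\mathcal T$. By the choice of $z_0$, that point has density at least $\Theta_\Phi(0)$. Upper semicontinuity now gives (1.1).

By Theorem B, $\operatorname{sing}u$ is a $C^\infty$ graph near $z_0$. Almost every point of this graph belongs to $\mathcal T$, so it coincides locally with the topological singular set. ∎
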